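# Rankin–Selberg convolutions and Beilinson's regulator in rank two

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Where do the extensions of a tensor product of two modular motives come from, once the Tate twist is so large that Beilinson's conjecture asks for two of them? Brown [Br] obtained extensions of a single modular motive from the relative completion of $\mathrm{SL}_2(\mathbb Z)$. He named Beilinson's conjecture for Rankin–Selberg convolutions as a goal of that theory (§1.4), and singled out the range of rank two as open (§17.3). This paper constructs extensions in that range and expresses the $L$-value through determinants of their regulators. The extensions come from special cycles on orthogonal Shimura varieties of large dimension.

### 1.1. Background

Let $f,g$ be newforms of trivial character, of any levels, and of weights $k\ge l\ge2$. Let $E$ be the field generated by their coefficients, and put
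$$M=M_f\otimes_EM_g(d).$$
We work with Nori's mixed motives over $\mathbb Q$. For $d\ge l$ there are three ranges.

**(i)** If $d<k$, the value $L(f\otimes g,d)$ is critical.

**(ii)** If $k\le d\le k+l-2$, the regulator has rank one. Classes are obtained by pushing Eisenstein classes forward along a diagonal. Their regulators were computed by Beilinson [Be], Scholl, and Brunault–Chida [BC]; see also [KLZ].

**(iii)** If $d\ge k+l-1$, the regulator has rank two, and the diagonal construction gives nothing.

A'Campo, Bekki and Horawa [ABH] recently studied a different case of rank two, attached to curves of genus two. They verify it numerically, and prove it for some modular curves using Siegel units.

### 1.2. Rank two

In range (iii) one has $F^0M=0$. An extension $\xi$ of $\mathbb Q$ by $M$ therefore has a unique lift $e$ of $1$ in $F^0$. Put
$$\rho(\xi)=e-\bar e\in M_{\mathbb C},\qquad \operatorname{reg}\xi=2\pi i\,\rho(\xi)\in M_B^-\otimes\mathbb R .$$
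Here $M_B^-$ is the $(-1)$-eigenspace of the real Frobenius $F_\infty$. It has dimension two over $E$, and determinants are taken in a basis of it. Values of $L$-functions are regarded as elements of $E\otimes\mathbb R$.

**Theorem 1.1.** *Let $d\ge\max(k+l,5)$. There are finitely many $\xi_a,\xi'_a\in\operatorname{Ext}^1(\mathbb Q,M)$ such that*
$$\sum_a\det(\operatorname{reg}\xi_a,\operatorname{reg}\xi'_a)=\pi^{2k+2l-2-4d}\,L(f\otimes g,d).\tag{1.1}$$
*In particular, the regulator $\operatorname{Ext}^1(\mathbb Q,M)\otimes\mathbb R\to M_B^-\otimes\mathbb R$ is surjective.*

By the functional equation, the right side of (1.1) is an $E^\times$-multiple of $L''(f\otimes g,k+l-1-d)$. Thus Beilinson's formula holds for an element of $\bigwedge^2_E\operatorname{Ext}^1(\mathbb Q,M)$ at every negative integer, except at $-1$ when $k=l=2$. What remains of the conjecture, in its formulation for mixed motives, is the upper bound $\dim_E\operatorname{Ext}^1\le2$.

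For the full modular group and distinct weights, a single determinant suffices.

**Theorem 1.2.** *Suppose that $f,g$ have level one, $k>l$ and $d\ge k+l$. Then there are two extensions $\xi,\xi'$ with*
$$\det(\operatorname{reg}\xi,\operatorname{reg}\xi')=\pi^{2k+2l-2-4d}L(f\otimes g,d).$$
*That is, the weak Beilinson conjecture holds for $M$ in Nori's category.*

### 1.3. Applications

- Take $f=g$ and $d\ge\max(2k,5)$ odd. Then $M=\operatorname{Sym}^2M_f(d)\oplus E(d-k+1)$, the space $M_B^-$ lies in the first summand, and $\zeta(d-k+1)\in\pi^{d-k+1}\mathbb Q^\times$. So Theorem 1.1 holds for $\operatorname{Sym}^2M_f(d)$, with right side $\pi^{3k-1-3d}L(\operatorname{Sym}^2f,d)$.
- By modularity, Theorem 1.1 applies to $H^1(A)\otimes H^1(A')(d)$ for all elliptic curves $A,A'$ over $\mathbb Q$ and all $d\ge5$.

### 1.4. Outlook

The method misses the point $d=k+l-1$ and the case $(k,l,d)=(2,2,4)$. It gives no upper bound on $\operatorname{Ext}^1$. I also do not prove that the extensions come from higher Chow groups, or that they occur inside the relative completion, as Brown conjectures.

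### 1.5. Plan

Part I constructs a theta kernel for $\mathrm O(2,2)\times\mathrm{Sp}_{2r}$ with values in the higher coherent cohomology of a Siegel variety. Its main result is the non-vanishing of an archimedean pairing in all weights and twists. Part II shows that periods of this kernel are regulators of motivic extensions. Part III compares Serre duality with the Rallis inner product formula.

Several ideas are borrowed. The kernel extends the forms of Kudla–Millson [KM] and Funke–Millson [FM]. Its first transgression appears in Garcia–Sankaran [GS], and the use of Berezin integrals follows Mathai–Quillen [MQ]. Part II is a Čech version of the embedding trick of Borcherds [Bc] and Yuan–Zhang–Zhang [YZZ]. Computing a determinant of regulators by an integral of top degree goes back to Borel [Bo]. A relation between regulators and coherent cohomology of Siegel threefolds is studied by Horawa–Prasanna [HP].

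## 2. Basic notation and reminders

### 2.1. Numerical conventions

Put
$$\lambda_1=\tfrac{k+l-4}2,\qquad\lambda_2=\tfrac{k-l}2,\qquad r=d-\lambda_1,$$
$$D=\tfrac{r(r+1)}2,\qquad q=2r-3,\qquad m=D-2q=\tfrac{(r-3)(r-4)}2 .$$
The hypothesis on $d$ reads
$$r\ge4+\max(\lambda_1,1).\tag{2.1}$$

### 2.2. The Weil representation

Let $G=\mathrm{Sp}_{2r}$, and let $K\cong\mathrm U(r)$ be the stabiliser of the point $(i/2\pi)1_r$ of Siegel space. Write $\mathfrak g=\mathfrak p^-\oplus\mathfrak k\oplus\mathfrak p^+$ and $\mathfrak q=\mathfrak k\oplus\mathfrak p^-$.

Let $W=W_+\oplus W_-$ be the standard rational quadratic space of signature $(n,2)$, with $n\equiv2\bmod8$. On functions on $W_{\mathbb R}^r$ consider the $W$-valued operators
$$a_i=\tfrac12(x_i-\nabla_i),\qquad b_i=x_i+\nabla_i\qquad(1\le i\le r),$$
where the gradient is taken for the indefinite form. They satisfy $[(b_i,y),(a_j,y')]=\delta_{ij}(y,y')$. The algebras $\mathfrak p^+,\mathfrak p^-,\mathfrak k$ act by
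$$(a_i,a_j),\qquad(b_i,b_j),\qquad(a_i,b_j)+\tfrac12\delta_{ij}\dim W.$$
These bases fix a rational structure on $\mathfrak g$. We use two modules.

- $S_W$ is generated by the Gaussian $e^{-|x|^2/2}$. It consists of the polynomials in the $W_+$-components of $a$ and the $W_-$-components of $b$.
- $F_W$ is generated by a vector killed by $b$. It equals $\operatorname{Pol}(W^r)\otimes\det^{\dim W/2}$, with $\mathfrak p^-$ acting by Laplacians.

### 2.3. Coherent cohomology

For $(\mathfrak q,K)$-modules $U,U'$, let
$$C^\bullet(U,U')=\operatorname{Hom}_K(\textstyle\bigwedge^\bullet\mathfrak p^-\otimes U,\,U')$$
be the relative cochain complex. Fix a sufficiently small principal congruence subgroup $\Gamma$. Let $\mathcal A$ be the space of $K$-finite functions of uniform moderate growth on $\Gamma\backslash G(\mathbb R)$. Let $\mathcal S$ be the subspace of functions all of whose derivatives decrease rapidly.

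A finite-dimensional $U$ defines an automorphic vector bundle. The complexes $C^\bullet(U,\mathcal A)$ and $C^\bullet(U,\mathcal S)$ compute the cohomology $H^\bullet(U)$ and $H_c^\bullet(U)$ of its canonical and subcanonical extensions to a toroidal compactification [H2, Su].

For rational $U$ these groups have algebraic $\mathbb Q$-structures [H1]. We use the model for which a holomorphic form is rational exactly when its Fourier coefficients are. The following operations are rational.

- Cup products, and composition with rational cocycles in $C^\bullet(U',U)$.
- The chain map $y\mapsto y^\sharp$ which extends a cochain $\mathfrak p^+$-linearly to $U^\sharp=\operatorname{Sym}\mathfrak p^+\otimes U$. On finite-dimensional submodules this is the Maass–Shimura operator. With our base point it is a rational expression in $(2\pi i)^{-1}\partial_\tau$ and $(\pi\operatorname{Im}\tau)^{-1}$.
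- The mean value $\int:H_c^D(\det^{r+1})\to\mathbb C$. By Hirzebruch–Mumford proportionality, it is a rational multiple of the trace of Serre duality.

### 2.4. Motives

Nori motivic sheaves have six operations, with an $\infty$-categorical enhancement compatible with Hodge realisation [IM, Tu].

Let $X_W$ be a Shimura variety over $\mathbb Q$ for $\mathrm{GSpin}(W)$, of neat level. Rational representations of $\mathrm{SO}(W)$ define Nori local systems on $X_W$, compatibly with pull-back. Indeed, the invariant tensors of the Kuga–Satake scheme are morphisms of Nori motives at algebraic points [An, Ar]. They extend to morphisms of local systems because $H^0$ injects into a fibre. They descend to $\mathbb Q$ because their étale realisations do.

For a complex $R$ of motives, put
$$\operatorname{Mot}(R)=R\!\operatorname{Hom}(\mathbb Q,R),\qquad\operatorname{Del}(R)=\operatorname{fibre}(F^0R\oplus\bar F^0R\to R_{\mathbb C}).$$
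There is a natural map $\operatorname{Mot}\to\operatorname{Del}$. For $R=M$ it induces $\rho$ on $H^1$.

Forms of uniform moderate growth compute the cohomology of the above local systems together with its Hodge filtration. To see this, apply [H2, Su] to the graded pieces. So $\operatorname{Del}(R\Gamma(X_W,\mathbb L)(r))$ is computed by such forms on $X_W\times[0,1]$ which are polynomial in $t$, lie in $F^r$ at $t=0$, and lie in $\bar F^r$ at $t=1$.

### 2.5. The split space

Let $V=M_2(\mathbb Q)$ with $(x,x)=2\det x$. Put $H=\mathrm{SO}(V)$ and $X=X_V$, and let $\mathbb D$ be the symmetric domain. Let $V_\lambda=\operatorname{Sym}^{k-2}\boxtimes\operatorname{Sym}^{l-2}$, of highest weight $(\lambda_1,\lambda_2)$. The affine surface $X$ is finite over a product of modular curves, which gives a morphism
$$R\Gamma(X,V_\lambda)(r)\to M[-2].\tag{2.2}$$
On forms it is integration against the harmonic cusp forms $\Omega$ built from the conjugates of $f$ and $g$. Each $\Omega$ has degree one on each curve and takes values in an extreme weight line of $V_\lambda$.

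Write $V_\lambda\otimes F^\lambda$ for the $V_\lambda$-isotypic part of $F_V$. Let $N\subset F^\lambda$ be the space of harmonic polynomials. By [KV], the map $N^\sharp\to F^\lambda$ is onto and $N=N_0\otimes\det^2$. The constituents of $N_0$ have the following highest weights:

- $(\lambda_1,\lambda_2)$, if $\lambda_2>0$;
- $(\lambda_1)$ and $(\lambda_1,1,1)$, if $\lambda_1>\lambda_2=0$;
- $0$ and $(1,1,1,1)$, if $\lambda_1=0$.

The extreme weight vectors of each constituent are products of minors in isotropic coordinates.

### 2.6. A Schwartz function

Let $\Sigma$ consist of $2$, the primes dividing the levels, and one further prime $p_1$. Put $K_{p_1}=\mathrm O(V)(\mathbb Z_{p_1})$ and $\chi_{p_1}=\det$. For the other $p\in\Sigma$, let $K_p\subset H(\mathbb Q_p)$ be a compact open subgroup fixing the automorphic form $f\otimes g$, and put $\chi_p=1$.

Define $\varphi=\otimes\varphi_p$ on $V(\mathbb A_f)^r$ as follows. Outside $\Sigma$, it is the characteristic function of $M_2(\mathbb Z_p)^r$. For $p\in\Sigma$, let $U_p$ be the orbit of a basis of $V$ under a sufficiently deep congruence subgroup of $\mathrm{GL}(V_p)$. Set $\varphi_p=\chi_p(h)$ on $hU_p\times M_2(\mathbb Z_p)^{r-4}$ for $h\in K_p$, and $\varphi_p=0$ elsewhere. Then $\varphi$ is rational and has two properties.

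**(A)** For $p\in\Sigma$, the function $h\mapsto\langle h\varphi_p,\varphi_p\rangle$ on $\mathrm O(V_p)$ is a non-zero rational multiple of $\chi_p1_{K_p}$.

**(B)** All $G(\mathbb A_f)$-translates of $\varphi$ vanish on the vectors $(0,\dots,0,x)$.

Property (B) holds because every vector of $V_{p_1}$ is fixed by a reflection in $K_{p_1}$.

## Part I: Analysis: a secondary theta kernel

## 3. The cocycle

### 3.1. Coordinates

Choose isotropic $e,e'\in W_-\otimes\mathbb Q(i)$ with $(e,e')=1$. Let $z$ be the $W_+$-component of $a$, and put $w=(b,e)$, $w'=(b,e')$. Then $S_W=\mathbb C[z,w,w']$.

We record a linear map $F_W\to S_W$ by its value on $\exp\sum(a_i,u_i)$, a power series in $u\in W_{\mathbb C}^r$. Write $u_+$ for the $W_+$-component of $u$, and put $v=(u,e)$, $v'=(u,e')$.

Let $\sigma=(\sigma_{ij})$ be the symmetric matrix of odd generators of $\bigwedge(\mathfrak p^-)^*$. Let $\varpi=\kappa\wedge e+\kappa'\wedge e'$ be the non-compact part of the Maurer–Cartan form of $\mathrm{SO}(W)$. Here $\kappa,\kappa'$ are $W_+$-valued forms, labelled so that $\kappa$ has type $(1,0)$.

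Consider the relative cochains of $\mathfrak{so}(W)\oplus\mathfrak q$ with values in $\operatorname{Hom}(F_W,S_W)$, tensored with forms on $[0,1]$. With sums over indices understood, their differential is
$$\begin{aligned}
dt\,\partial_t&+\tfrac12(\partial_z\sigma\partial_z-u_+\sigma u_+)+w\sigma w'-v\sigma v'\\
&+(\kappa,z)w+(\kappa,\partial_z)\partial_{w'}-v(\kappa,\partial_{u_+})+(\kappa,u_+)\partial_{v'}\\
&+(\kappa',z)w'+(\kappa',\partial_z)\partial_{w}-v'(\kappa',\partial_{u_+})+(\kappa',u_+)\partial_{v}.
\end{aligned}$$

### 3.2. Definition

Introduce the odd vectors
$$\alpha=(\kappa,z)+\sigma\big(tw'+(1-t)v'\big),\qquad\alpha'=(\kappa',z)+\sigma\big((1-t)w+tv\big).$$
Treating their entries as free odd variables, put $\Delta=\sum\sigma_{ij}\partial_{\alpha_i}\partial_{\alpha'_j}$ and
$$\Phi_W=e^{(u_+,z)}\,(1+dt\,\Delta)\,\alpha_1\cdots\alpha_r\,\alpha'_1\cdots\alpha'_r .\tag{3.1}$$
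This cochain is visibly equivariant for $K\times\mathrm{SO}(n)\times\mathrm{SO}(2)$.

**Proposition 3.1.**

1. *$\Phi_W$ is a cocycle of degree $2r$.*
2. *It lies in $F^r$ at $t=0$ and in $\bar F^r$ at $t=1$.*
3. *It is $\mathfrak p^+$-linear.*
4. *If $L$ is positive definite, the restriction of $\Phi_{W\oplus L}$ to $\mathfrak{so}(W)$ and to $u\in W^r$ is $\Phi_W$ times the Gaussian of $L^r$.*
5. *There is a constant $c_r\in\pi^{-r}\mathbb Q(i)^\times$ such that $c_r\Phi_W$, at $\sigma=0$, is the Schwartz form of Funke–Millson.*

*Proof.* (1) Conjugation by $e^{(u_+,z)}$ replaces $\partial_z$ by $\partial_z+u_+$ and $\partial_{u_+}$ by $z$. On functions of $\alpha,\alpha'$ we have $\partial_z=\kappa\partial_\alpha+\kappa'\partial_{\alpha'}$ and
$$\partial_{w'}=t\sigma\partial_\alpha,\quad\partial_{v'}=(1-t)\sigma\partial_\alpha,\quad\partial_w=(1-t)\sigma\partial_{\alpha'},\quad\partial_v=t\sigma\partial_{\alpha'}.$$
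The terms containing $u_+$ cancel, because $\sigma$ anticommutes with $\kappa$ and $\kappa'$. The three terms of second order are $(\kappa,\kappa')\Delta$ multiplied by $-1$, $t$ and $1-t$, so they also cancel.

Put $y=w-v$ and $y'=w'-v'$. What remains of the differential is $\mathfrak m+dt\,\mathfrak n$, where
$$\mathfrak m=y\cdot\alpha+y'\cdot\alpha',\qquad\mathfrak n=y'\sigma\partial_\alpha-y\sigma\partial_{\alpha'}.$$
Now $\mathfrak m$ kills the product of all the $\alpha_i,\alpha'_i$, and $\mathfrak m\Delta+\Delta\mathfrak m=\mathfrak n$. This proves (1).

(2) The coefficients $v'$ and $v$ have Hodge types $(1,-1)$ and $(-1,1)$. At $t=0$ each $\alpha_i$ has first Hodge index $1$, and each $\alpha'_i$ has first index $0$. The case $t=1$ is symmetric.

(3) This is the identity $\partial_{w_i}\partial_{w'_j}\Phi=\partial_{v_i}\partial_{v'_j}\Phi$. Both sides carry the same factor $t(1-t)$.

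(4) This is clear from (3.1).

(5) At $\sigma=0$, a polynomial $P$ is sent to $P(z)\prod(\kappa,z_i)\prod(\kappa',z_i)$. This is the definition in [FM, §5]. The factor $\pi^{-r}$ comes from rescaling $x$ by $\sqrt{2\pi}$ to pass between the two base points. ∎

### 3.3. Theta series

Let $\Theta_W$ be the theta series of $c_r\Phi_W$ and of a finite Schwartz function. For $W=V$ we always use $\varphi$.

Forms on $\mathbb D$ with values in $V_\lambda$ have Hodge indices at most $2+\lambda_1<r$. By Proposition 3.1(2), the $V_\lambda$-component of $\Phi_V$ vanishes at both ends of $[0,1]$. Its integral $\Upsilon$ over $[0,1]$ is therefore a cocycle of degree $2r-1$. The integrals $\int_{X\times[0,1]}\Theta_V\wedge\Omega$ thus define a cocycle
$$\mathbf x\in C^q(F^\lambda,\mathcal A)\otimes M_{\mathbb C}.$$
Let $x$ be its restriction to $N$. By Proposition 3.1(3), $x^\sharp$ is the pull-back of $\mathbf x$ to $N^\sharp$.

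The space $V^-=(V,-(\ ,\ ))$ also has signature $(2,2)$. It gives $\Phi^-,\Upsilon^-,\mathbf x^-,x^-$ on the same real manifold $X$, using the same $\varphi$ and $\Omega$.

Right multiplication by $\delta=\operatorname{diag}(1,-1)$ is an isometry $V^-\to V$. We use it to identify $F_{V^-}$ with $F_V$. It induces complex conjugation on the second modular curve. Hence, with $F'=1\otimes F_\infty$ acting on $M_B$,
$$\mathbf x^-(\varphi)=\pm F'\,\mathbf x(\varphi^\delta).\tag{3.2}$$

## 4. The archimedean pairing

Integration over $V_{\mathbb R}^r$ is an invariant pairing $\langle\ ,\ \rangle:S_V\otimes S_{V^-}\to\mathbb C$. Let $\beta\in C^m(\det^{r+1},F^\lambda\otimes F^\lambda)$. Contracting $V_\lambda\otimes V_\lambda$, we obtain an invariant $4$-form $\langle\Upsilon,\Upsilon^-\rangle\circ\beta$ on $\mathbb D$.

**Theorem 4.1.** *There is a rational $\beta$ for which this form lies in $\pi^{2r}\mathbb Q(i)^\times$ times the hyperbolic volume form.*

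### 4.1. A Berezin integral

Let $\Xi=(\Xi_1,\dots,\Xi_r)$ be odd vectors in $V_{\mathbb C}$. Let $Z$ be an odd antisymmetric endomorphism, and let $U\in V_{\mathbb C}^r$. Put
$$Q_\Xi(Z)=\tfrac12\sum\sigma_{ij}(Z\Xi_i,\Xi_j),\qquad I(Z,U)=\int d\Xi\;\exp\big((\Xi,\sigma U)-Q_\Xi(Z)\big).$$
Write $\operatorname{vol}(Z)$ for the product of the six entries of $Z$. Let $\mathcal P$ be the irreducible $\mathrm{GL}_r$-module of polynomials of degree $r-3$ in the maximal minors of $U$.

**Lemma 4.2.** *The part of $I(Z,U)$ of degree six in $Z$ is $\operatorname{vol}(Z)\,\mathcal C(U)$, where $\mathcal C$ is a non-zero element of $\mathcal P\otimes\bigwedge^{2q}(\mathfrak p^-)^*$.*

*Proof.* In an orthonormal basis, the exponent is $-\frac12\sum\sigma_{ij}Y_{ij}$ with
$$Y=\Xi^tU+U^t\Xi+\Xi^tZ\Xi.$$
This is invariant under $\mathrm{GL}_4$ acting dually on $\Xi$ and on $(U,Z)$. Under this action $d\Xi$ has weight $\det^r$ and $\operatorname{vol}(Z)$ has weight $\det^3$. Hence $\mathcal C(hU)=\det(h)^{r-3}\mathcal C(U)$, so $\mathcal C$ has coefficients in $\mathcal P$. Its degree in $\sigma$ is $4r-6=2q$.

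Take $U=(1_4\ \,0)$. There are $2q$ pairs $i\le j$ with $i\le4$. The coefficient of the product of these $\sigma_{ij}$ is a non-zero multiple of $\int d\Xi\prod Y_{ij}$.

Let $\Xi_0$ be the block formed by the first four columns of $\Xi$. For $j>4$, the vector $(Y_{ij})_{i\le4}$ equals $(1+\Xi_0^tZ)\Xi_j$. Integrating over these columns gives $\det(1+\Xi_0^tZ)^{r-4}$.

Now substitute $\Xi_0=AR$, where $R=(1-ZA/2)^{-1}$. Then $d\Xi_0=(1-AZ/2)^{-1}\,dA\;R$. For odd matrices one has
$$\det(1-AZ/2)\det(1-ZA/2)=1,$$
so the Jacobian is $1$, and $\det R$ equals $\gamma:=\det(1-AZ/2)$.

The upper $4\times4$ block of $Y$ becomes $R^t(A+A^t)R$. The product of its ten entries is $\gamma^5$ times the delta function of the locus $A^t=-A$. On that locus $1+\Xi_0^tZ=R^t(1-AZ/2)$, which has determinant $\gamma^2$. Our coefficient is therefore a non-zero multiple of
$$\int_{A^t=-A}dA\;\det(1-AZ/2)^{2r-3}.$$

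Regard $A$ and $Z$ as the holomorphic and antiholomorphic cotangent variables at a point of the six-dimensional variety of isotropic $4$-planes in $\mathbb C^8$. The curvature of the tautological bundle $\mathcal T$ is a multiple of $AZ$. So the last integral is a non-zero multiple of the Chern number $c_6\big((\mathcal T^\vee)^{\oplus(2r-3)}\big)$. Since $\mathcal T^\vee$ is globally generated and $2r-3\ge6$, this number is at least $c_1(\mathcal T^\vee)^6>0$. ∎

### 4.2. Proof of Theorem 4.1

Put $\Psi=\psi e'+\psi'e$, with $\psi,\psi'$ odd. Define $T$ on $V_-$ by $Te'=te'$ and $Te=(1-t)e$. Writing the product in (3.1) as $\pm\int d\Psi\,e^{\psi\alpha+\psi'\alpha'}$ gives
$$\Phi=\pm\int d\Psi\,\exp\Big((u_+-\varpi\Psi,a)+(T\Psi,\sigma b)+((1-T)\Psi,\sigma u)-Q_\Psi(dT)\Big),$$
applied to the Gaussian. The same formula, with the sign of the bilinear form reversed, gives $\Phi^-$. Its variables are $u^-$, $t^-$, and $\Psi^-,T^-$ on $V_+$.

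The transposes of $a^-,b^-$ under $\langle\ ,\ \rangle$ are $a,b$. The commutation relations therefore show that $\langle\Phi,\Phi^-\rangle$ is $\pm\pi^{2r}$ times the Berezin integral of the exponential of
$$\begin{aligned}
&(T\Psi,\sigma(u^--\varpi\Psi^-))+((1-T)\Psi,\sigma u)-Q_\Psi(dT)\\
-\,&(T^-\Psi^-,\sigma(u-\varpi\Psi))-((1-T^-)\Psi^-,\sigma u^-)+Q_{\Psi^-}(dT^-).
\end{aligned}$$
Put $\Xi=\Psi-\Psi^-$ and $\mathsf T=T\oplus(1-T^-)$. The adjoint of $\mathsf T$ is $1-\mathsf T$, and the two terms containing $\varpi$ add up to $-Q_\Xi([\varpi,\mathsf T])$. Up to a factor in $\mathbb Q(i)^\times$, we obtain
$$\langle\Phi,\Phi^-\rangle=\pi^{2r}\,I\big(d\mathsf T+[\varpi,\mathsf T],\ \mathsf Tu+(1-\mathsf T)u^-\big).$$

The form $\operatorname{vol}(d\mathsf T+[\varpi,\mathsf T])$ contains one factor for each root of $H$. Put $h=\mathsf T(1-\mathsf T)^{-1}\in H(\mathbb C)$. By Lemma 4.2, the part of top degree on $\mathbb D\times[0,1]^2$ is a multiple, by an element of $\pi^{2r}\mathbb Q(i)^\times$, of
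$$(t-t^-)^2(1-t-t^-)^2\,\big(t(1-t)\,t^-(1-t^-)\big)^{r-3}\;\mathcal C(hu+u^-)\;dt\,dt^-\operatorname{vol}_{\mathbb D}.\tag{4.1}$$

The wedge pairing $\bigwedge^m\times\bigwedge^{2q}\to\bigwedge^D$ is perfect. So there is a rational equivariant cochain
$$\beta_0=\sum_\nu\beta_\nu(\sigma)\otimes P_\nu(\partial_u+\partial_{u^-}),\qquad P_\nu\in\mathcal P,$$
which is non-zero on $\mathcal C(u+u^-)$. It is invariant under the diagonal action of $H$. Let $\beta$ be its $V_\lambda$-isotypic part in the variable $u$.

Fix a non-zero $P\in\mathcal P$, and let $P_\lambda$ be the $V_\lambda$-isotypic part of $P(u+u^-)$. Substituting $u^-=h'u$ in $P(u+u^-)$ gives $\det(1+h')^{r-3}P(u)$. Moreover $V_\lambda$ occurs in $(\bigwedge^\bullet V)^{\otimes(r-3)}$, because $\lambda_1\le r-3$. Hence $P_\lambda\ne0$.

By Schur's lemma, the value of $\beta$ on $\mathcal C(hu+u^-)$ is a non-zero constant times $(hP_\lambda,P_\lambda)$, for the standard positive definite Hermitian product on polynomials. This is a class function and a sum of matrix coefficients of $V_\lambda$, and it is positive at $h=1$. It is therefore a non-zero multiple of the character $\chi_\lambda(h)$.

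It remains to integrate (4.1), with $\chi_\lambda(h)$ in place of $\mathcal C$, over the unit square. The eigenvalues of $h$ are $(t/(1-t))^{\pm1}$ and $(t^-/(1-t^-))^{\pm1}$. They are positive, so $\chi_\lambda(h)>0$. Since $\lambda_1\le r-3$, the integrand is a polynomial with rational coefficients. The integral is thus a positive rational number. ∎

## 5. Behaviour at the boundary

The cocycle $x$ is not cuspidal. Serre duality can be applied to it because of the following result.

**Proposition 5.1.** *All derivatives of $x$ are square-integrable. There is a cochain $y$, with all derivatives square-integrable, such that $x-\bar\partial y$ has values in $\mathcal S$. The same holds for $x^-$.*

*Proof.* **Constant terms.** Let $\mathcal T_s$ be the space of theta lifts to $\mathrm{Sp}_{2s}$, of our fixed level, of the cuspidal representations of $H$ attached to $f\otimes g$ and its conjugates.

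Let $P$ be the stabiliser of a rational isotropic flag whose largest member $I$ has dimension $r-s$. Translating by $G(\mathbb Z)$, we may take $P$ standard. By the tower formula of Rallis [Ra], the constant term of a theta lift along $P$ is the lift to $\mathrm{Sp}_{2s}$ obtained by setting the first $r-s$ vectors equal to zero.

This constant term lies in the module $\mathcal A_P$ induced from $\mathcal T_s\otimes\det(\,\cdot\,|I)^2$ on the identity component of $P(\mathbb R)$. For $P'\subset P$, constant terms map $\mathcal A_P$ to $\mathcal A_{P'}$.

All cuspidal exponents are thus of the form $(2,\dots,2)$. In the usual coordinates on a Siegel set, our theta lifts and the elements of $\mathcal A_P$ are $O((y_1\cdots y_r)^2)$ [MW, I.4.1]. Half the sum of the positive roots is $(r,\dots,1)$, and $r>3$. So these functions are square-integrable on Siegel sets.

**An acyclic subcomplex.** By Frobenius reciprocity, $C^\bullet(N,\mathcal A_P)$ is the relative cochain complex of $\mathfrak q\cap\operatorname{Lie}(P)_{\mathbb C}$ with values in $\operatorname{Hom}(N,\mathcal T_s\otimes\det^2)$. This Lie algebra is $\mathfrak l_P\oplus\mathfrak u_P$, where $\mathfrak u_P$ is nilpotent. The summand $\mathfrak l_P$ is the product of the general linear blocks of the flag and the algebra $\mathfrak q$ of $\mathrm{Sp}_{2s}$.

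A suitable central element of $\mathfrak l_P$ has positive weights on $\mathfrak u_P$. It has weights $\le0$ on the coefficients, since $N_0$ is polynomial. Let $\mathcal N_P$ be the part of the complex of negative weight. It is acyclic by Cartan's homotopy formula.

The subcomplex $\mathcal N_P$ is the kernel of restriction to $\mathfrak l_P$ and to those polynomials in $N$ which involve only the last $s$ vectors. Hence constant terms map $\mathcal N_P$ to $\mathcal N_{P'}$.

**The constant term $x_P$ lies in $\mathcal N_P$.** It suffices to treat maximal $P$. If $s\le1$, then $x_P=0$ by (B). Let $s\ge2$.

On $\mathfrak l_P$ the matrix $\sigma$ is block diagonal. So (3.1) factors as the cocycle in $r-s$ vectors, taken at $u=0$, times the cocycle in $s$ vectors.

Evaluated at $0\in V^{r-s}$, the first factor is an $H(\mathbb R)$-invariant form. Its terms of positive degree on $\mathbb D$ are killed by $\Omega$. The rest is a cocycle $A(t)+dt\,A_1(t)$, so $dA/dt$ is the coboundary of $A_1$. By (3.1), $A$ is a constant multiple of $(t(1-t))^{r-s}$, whereas $A_1$ has degree at most $2(r-s)-2$ in $t$. Comparing degrees gives $A=0$.

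The second factor, integrated against $\Omega$ over $X$, is a cocycle $A'(t)+dt\,A_1'(t)$. Fix a constituent of $N$. The form $\Omega$ selects definite degrees in $\kappa$ and $\kappa'$. By §2.5 it also selects definite degrees in $v$ and $v'$. So $A'$ is a constant multiple of a single monomial in $t$ and $1-t$, of degree $2s-2$. Since $A_1'$ has degree at most $2s-4$, we get $A'=0$.

Both factors are thus divisible by $dt$, and their product vanishes.

**Gluing.** The $x_P$ form a $0$-cocycle on the rational Tits building with coefficients in the acyclic complexes $\mathcal N_P$. It is therefore the total coboundary of a $\Gamma$-equivariant family $y_P\in\mathcal N_P$.

Outside a compact subset of $\Gamma\backslash G(\mathbb R)$, choose an equivariant partition of unity $\{\eta_P\}$ with bounded derivatives, indexed by the maximal parabolics. Choose it so that, on the support of $\eta_P$, the logarithm of the simple root defining $P$ is at least half the largest logarithm of a simple root.

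On the intersection of the supports of $\eta_{P_0},\dots,\eta_{P_n}$, each function above differs from its constant term along $P_0\cap\dots\cap P_n$ by a rapidly decreasing function [MW, I.2]. With the usual Čech signs, put
$$y=\sum_n\ \sum_{P_0,\dots,P_n}\pm\,\eta_{P_0}\,\bar\partial\eta_{P_1}\cdots\bar\partial\eta_{P_n}\;y_{P_0\cap\dots\cap P_n}.$$
Then $\bar\partial y=x$ modulo $\mathcal S$. The derivatives of $y$ are square-integrable by the first step. The assertion for $x^-$ follows from (3.2). ∎

## Part II: Hodge theory and the construction of extensions

## 6. Periods of the kernel are regulators

**Theorem 6.1.** *Let $\Lambda=\Lambda_0\otimes\det^2$, where $\Lambda_0$ is a polynomial representation of $\mathrm{GL}_r$ whose constituents all have $r$ non-zero rows. Let $\varepsilon\in C^m(\Lambda,F^\lambda)$ be a rational cocycle. Then, for any rational Schwartz function,*
$$[\mathbf x\circ\varepsilon]\in H^{q+m}(\Lambda)_{\mathbb Q}\otimes\rho\big(\operatorname{Ext}^1(\mathbb Q,M)\big).$$

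### 6.1. A cube of Shimura varieties

Let $\theta_i$, for $i\in I$, be the $8r$-th powers of the even theta constants of genus $r$. They have no common zero on the Satake compactification [Ig]. Each is the theta series of a positive definite space $L_i=\mathbb Q^{8r}$, for a rational Schwartz function $\varphi_i$.

For $J\subset I$, let $C_J$ be the complex of rational vector spaces computing $H^\bullet(\Lambda\otimes\det^{4r|J|})$. Multiplication by the $\theta_i$ makes $C_J$ covariant in $J$. The Koszul complex of the $\theta_i$ is exact on a toroidal compactification, so
$$C_\emptyset\simeq\operatorname*{holim}_{J\ne\emptyset}C_J.\tag{6.1}$$

Put $V_J=V\oplus\bigoplus_{i\in J}L_i$ and $\varphi_J=\varphi\otimes\bigotimes_{i\in J}\varphi_i$. Choose a neat level for $V_I$ which fixes $\varphi_I$, and intersect it with each $\mathrm{GSpin}(V_J)$. This gives a cube of Shimura varieties $X_J$ over $\mathbb Q$, with $X_\emptyset=X$.

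Consider the complex of representations of $\mathrm{SO}(V_J)$
$$\mathcal K_J=C^\bullet(\Lambda_0,\operatorname{Pol}(V_J^r)).$$
Inclusion of polynomials commutes with the Laplacians. Hence
$$R_J=R\Gamma(X_J,\mathcal K_J^\vee)(r)[2r]$$
is a contravariant cube of complexes of motives.

**Lemma 6.2.** *For $J\ne\emptyset$, the complex $R_J$ has no cohomology in negative degrees.*

*Proof.* The signature of $V_J$ is $(n,2)$ with $n>8r$. The quadrics $(u_i,u_j)$ therefore form a regular sequence, and $\mathcal K_J$ is a resolution of the harmonic tensors of type $\Lambda_0$. The highest weights of these tensors have exactly $r$ non-zero entries.

The Baily–Borel boundary has codimension $n-1$. In degrees below $2r$, cohomology thus equals intersection cohomology, which is $L^2$-cohomology [Lo]. So only unitary cohomological representations contribute.

These are classified by Levi subgroups [VZ]. If the Levi subgroup contains a factor $\mathrm U(p,1)$, the cohomology starts in degree $n-p\ge n/2>2r$. If it contains a factor $\mathrm{SO}(n-2p,2)$, the cohomology starts in degree $2p$. When $2p<2r$, the coefficients then have at most $p<r$ non-zero entries, which is excluded. ∎

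### 6.2. Proof of Theorem 6.1

Compose $\Theta_{V_J}$ with the cochains in $\mathcal K_J$. The result is a cocycle of degree $2r$ on the product of $X_J$, the Siegel variety and $[0,1]$, with values in $\mathcal K_J^\vee$. It satisfies the Hodge conditions of §2.4, by Proposition 3.1(2).

By Proposition 3.1(4), the cocycle for $J\cup\{i\}$ restricts on $X_J$ to exactly $\theta_i$ times the cocycle for $J$. Applying §2.4 to the product variety and using the Künneth formula, we obtain a morphism in the derived category of cubes
$$\Theta:C_J^\vee\longrightarrow\operatorname{Del}(R_J).$$

Restrict it to the non-empty subsets $J$. The source has cohomology in degrees $\le0$. By Lemma 6.2, both $\operatorname{Del}(R_J)$ and $\operatorname{Mot}(R_J)$ have cohomology in degrees $\ge0$. So a morphism from $C^\vee$ to either diagram is the same as a morphism of the diagrams of groups $H^0$.

On $H^0$, the morphism $\Theta$ is the cohomology class of the Funke–Millson theta series, by Proposition 3.1(5). According to [FM, Theorem 1.1], this class is a holomorphic Siegel modular form. It is cuspidal because $\Lambda_0$ has $r$ rows, and its Fourier coefficients are the classes of special cycles with coefficients.

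Each such class is a rational combination of Gysin images of invariant tensors on Shimura subvarieties defined over $\mathbb Q$. It therefore lies in $H^0\operatorname{Mot}(R_J)$. The Fourier coefficients span $H^0(C_J^\vee)$, and $H^0\operatorname{Mot}$ injects into $H^0\operatorname{Del}$. Hence, over the non-empty subsets, $\Theta$ lifts to a morphism of diagrams $C_J^\vee\to\operatorname{Mot}(R_J)$.

By (6.1), it follows that $\Theta_\emptyset$ factors as
$$C_\emptyset^\vee\simeq\operatorname*{hocolim}_{J\ne\emptyset}C_J^\vee\to\operatorname*{hocolim}_{J\ne\emptyset}\operatorname{Mot}(R_J)\to\operatorname{Mot}(R_\emptyset)\to\operatorname{Del}(R_\emptyset).$$

The cocycle $\varepsilon$ is a morphism $\mathcal K_\emptyset^\vee\to V_\lambda[m]$. Together with (2.2), it gives $R_\emptyset\to M[q+m+1]$. Taking cohomology in degree $-q-m$ yields
$$H^{q+m}(\Lambda)_{\mathbb Q}^\vee\longrightarrow\operatorname{Ext}^1(\mathbb Q,M)\overset{\rho}{\longrightarrow}M_{\mathbb C}.$$
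With coefficients in $V_\lambda$, the complexes $F^r$ and $\bar F^r$ vanish. So the composite is computed, up to sign, by integrating over $[0,1]$ and against the forms $\Omega$. It is therefore $\pm[\mathbf x\circ\varepsilon]$. ∎

## Part III: Regulators and $L$-values

## 7. Proof of Theorem 1.1

### 7.1. A rational bilinear form

Let $\beta$ be as in Theorem 4.1. Lift it to a rational cochain $\tilde\beta\in C^m(\det^{r+1},N^\sharp\otimes N^\sharp)$. Moving the elements of $\mathfrak p^+$ from one factor to the other, each with a minus sign, produces
$$\varepsilon\in C^m(\det{}^{r+1},N^\sharp\otimes N),\qquad\varepsilon'\in C^m(\det{}^{r+1},N\otimes N^\sharp).$$

**Lemma 7.1.** *The cochains $\beta,\tilde\beta,\varepsilon,\varepsilon'$ are cocycles.*

*Proof.* Each target is a polynomial representation twisted by $\det^4$. A non-zero cochain of degree $p$ therefore requires a constituent of $\bigwedge^p\operatorname{Sym}^2\mathbb C^r$ whose first row is at most $r-3$.

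These constituents have Frobenius symbols $(\pi_1,\pi_2,\dots\mid\pi_1-1,\pi_2-1,\dots)$, where $\pi_1>\pi_2>\cdots$ is a strict partition of $p$. The first row is $\pi_1+1$. So $\pi_1\le r-4$, which forces $p\le m$. Thus there are no non-zero cochains of degree $m+1$. ∎

For $y,y'\in C^q(N,\mathcal A)$, put
$$B(y,y')=\int(y^\sharp\otimes y'^\sharp)\circ\tilde\beta=\int(y^\sharp\otimes y')\circ\varepsilon=\int(y\otimes y'^\sharp)\circ\varepsilon'.$$
These integrals converge, and agree by integration by parts, in two cases. The first is when one argument has values in $\mathcal S$. The second is when both have square-integrable derivatives.

By §2.3, $B$ is a rational bilinear form on the finite-dimensional space $H_c^q(N)$. Choosing dual bases for its non-degenerate quotient, we find rational classes $y_a,y_a'$ such that
$$B(y,y')=\sum_aB(y,y_a')\,B(y_a,y')\qquad\text{for all }y,y'\in H_c^q(N).$$
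Apply this to the rapidly decreasing representatives of $x$ and $x^-$ from Proposition 5.1. By that proposition and Stokes' theorem, replacing them by $x$ and $x^-$ changes none of the terms.

Put $\Lambda=N^\vee\otimes\det^{r+1}$. Then $\Lambda_0=N_0^\vee\otimes\det^{r-3}$. By §2.5 and (2.1), the last row of each of its constituents is at least
$$r-3-\max(\lambda_1,1)\ge1.$$
View $\varepsilon$ as a cocycle in $C^m(\Lambda,N^\sharp)$, and project it to $F^\lambda$. Then $B(x,y_a')$ is the Serre pairing of $[\mathbf x\circ\varepsilon]$ with the rational class $y_a'$. By Theorem 6.1, it equals $\rho(\xi_a)$ for some extension $\xi_a$.

The same argument with $\varepsilon'$ and (3.2) gives $B(y_a,x^-)=F'\rho(\xi_a')$. Therefore
$$\int(\mathbf x\otimes\mathbf x^-)\circ\beta=B(x,x^-)=\sum_a\rho(\xi_a)\otimes F'\rho(\xi'_a).\tag{7.1}$$

### 7.2. The inner product formula

Fix an embedding of $E$, so that $M_{\mathbb C}$ has dimension four. Poincaré duality turns the left side of (7.1) into an endomorphism of $M_{\mathbb C}$. We compute its trace.

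Since $r>3$, the Siegel–Weil formula for $\mathrm{Sp}_{2r}\times\mathrm O(4,4)$ is in its convergent range. It gives the Rallis inner product formula [L1]. For cusp forms $\phi,\phi'$ on $H$ and adelic Schwartz functions $\psi,\psi'$, the integral of $\theta_V(\psi,\phi)\,\theta_{V^-}(\psi',\phi')$ over $G(\mathbb Q)\backslash G(\mathbb A)$ is a fixed non-zero rational multiple of
$$\iint\sum_{\gamma\in\mathrm O(V)(\mathbb Q)}\langle\gamma h\psi,h'\psi'\rangle\,\phi(h)\,\phi'(h')\,dh\,dh'.$$
By (A) at the prime $2$, only $\gamma\in H(\mathbb Q)$ contribute. Our endomorphism is therefore a rational multiple of $c_r^2$ times a product of local convolution operators.

At $p\in\Sigma$, the local operator is a non-zero rational scalar, by (A).

At $p\notin\Sigma$, it is the unramified doubling integral [L1]
$$\frac{L_p(f\otimes g,\,r+\lambda_1)}{\zeta_p(2r-2)\,\zeta_p(2r)}.$$
Recall that $r+\lambda_1=d$.

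At infinity, it is convolution with $\mathsf k(h)=\langle h\Upsilon,\Upsilon^-\rangle\circ\beta$. This is a closed invariant $4$-form on $\mathbb D\times\mathbb D$ with values in $\operatorname{End}V_\lambda$. In Cartan coordinates its coefficients are $O((\cosh t_1\cosh t_2)^{-r})$, so they are integrable Schwartz functions on $H(\mathbb R)$. Thus $\mathsf k$ acts as a chain map on the relative Lie algebra complex of $\pi_\infty\otimes V_\lambda$, for every unitary representation $\pi_\infty$.

By the Plancherel formula, the restriction of $\mathsf k$ to the diagonal is the integral of the supertraces of these chain maps. Each supertrace may be computed on cohomology. The only tempered representations with such cohomology are two discrete series. Their cohomology lies in degree two, and its direct sum is $M_{\mathbb C}$. Their common formal degree, for the hyperbolic measure, lies in $\pi^{-2}\mathbb Q^\times$. By Theorem 4.1,
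$$\operatorname{tr}(\mathsf k\mid M_{\mathbb C})\in\pi^{2r+2}\,\mathbb Q(i)^\times.$$

Now $c_r^2\in\pi^{-2r}\mathbb Q(i)^\times$ and $\zeta(2r-2)\zeta(2r)\in\pi^{4r-2}\mathbb Q^\times$. Taking traces in (7.1) gives
$$\sum_a\big(\rho(\xi_a),F'\rho(\xi_a')\big)=c\,\pi^{4-4r}L^\Sigma(f\otimes g,d),\tag{7.2}$$
where $c\in\mathbb Q(i)^\times$ is independent of the embedding of $E$.

### 7.3. Conclusion

The Poincaré pairing in (7.2) is the tensor product of the alternating pairings on $M_f$ and $M_g$. Since $F_\infty$ reverses the second of them, the form $(\,\cdot\,,F'\,\cdot\,)$ is alternating. It is non-degenerate on each eigenspace of $F_\infty$. On $M_B^-$ it is therefore an $E^\times$-multiple of the determinant.

The left side of (7.2) is real, so $c$ is rational. The Euler factors at $\Sigma$ lie in $E^\times$, and they can be absorbed into the $\xi_a$. Multiply (7.2) by $(2\pi i)^2$ and use $6-4r=2k+2l-2-4d$. This gives (1.1).

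The Euler product converges absolutely at $d$, so the right side of (1.1) is non-zero at every embedding of $E$. Surjectivity of the regulator follows. ∎

## 8. The full modular group

Now suppose that $f,g$ have level one and $k>l$. Take for $\varphi$ the characteristic function of $M_2(\hat{\mathbb Z})^r$, with $\Sigma=\emptyset$. The proof above remains valid, for the following two reasons.

- Property (B) was used only for $s\le1$ in §5. Since $\lambda_2>0$, no non-zero element of $N$ involves just one vector, so $x_P\in\mathcal N_P$ automatically.
- Property (A) was used to discard the elements $\gamma$ of determinant $-1$. These pair $f\otimes g$ with $g\otimes f$, and so contribute zero.

The Hecke algebra of $G$ acts rationally on the part of level one of the interior cohomology $\operatorname{im}(H_c^q(N)\to H^q(N))$. The components of $x$ are eigenclasses. Their eigenvalues, which lie in $E$, are those of the unramified local theta lifts of $f\otimes g$.

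**Proposition 8.1.** *This eigenspace has dimension at most two.*

*Proof.* Interior classes are represented by square-integrable harmonic forms [H2]. So it suffices to bound $\sum\dim C^q(N,\Pi_\infty)$, where $\Pi$ runs over the summands of the discrete spectrum with the given finite part.

**The global count.** We use the theorem of Howe and Li [Ho, L2]. Suppose $r>4$ and one local component of $\Pi$ is the theta lift of a unitary representation of a quaternary orthogonal group. Then $\Pi$ is everywhere locally the theta lift of an automorphic representation $\pi'$ of $\mathrm O(V')$, for a rational quaternary space $V'$. Moreover, the multiplicity of $\Pi$ is at most that of $\pi'$.

In our case the finite places force $V'=V$ and determine the finite part of $\pi'$. Unramified automorphic forms on $\mathrm O(V)$ are functions on $(\mathrm{SL}_2(\mathbb Z)\backslash\mathrm{SL}_2(\mathbb R))^2$. The exterior square of the Satake parameters determines $\operatorname{Ad}f\boxplus\operatorname{Ad}g$, and hence the set $\{f,g\}$ [Rk].

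So the relevant forms are generated by $f\otimes g$ and $g\otimes f$. They make up two discrete series $\pi_1,\pi_2$ of $\mathrm O(2,2)$, each occurring once.

Every $\mathrm O(2)\times\mathrm O(2)$-type $(m_+,m_-)$ of $\pi_1\oplus\pi_2$ satisfies
$$m_++m_-\ge k=\lambda_1+\lambda_2+2,\qquad|m_+-m_-|\ge l=\lambda_1-\lambda_2+2.\tag{8.1}$$
The two types giving equality in both conditions occur once each.

**The local count.** Modulo the products $\sum_iz_iw_i$ and $\sum_iz_iw_i'$, the ring $S_V$ is
$$\bigoplus_{\mu,\nu}S_\mu(V_+)\otimes S_\nu(V_-)\otimes\tau_{\mu\nu},$$
where $\tau_{\mu\nu}$ has highest weight $(\mu_1,\mu_2,0,\dots,0,-\nu_2,-\nu_1)$. A lift of this space generates $S_V$ over $\mathfrak{so}(V)$. Hence the multiplicity of $\tau_{\mu\nu}$ in the theta lift of $\pi_i$ is at most
$$\dim\operatorname{Hom}_{\mathrm O(2)\times\mathrm O(2)}\big(S_\mu(V_+)\otimes S_\nu(V_-),\,\pi_i\big).$$

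A non-zero cochain requires $N\subset\tau_{\mu\nu}\otimes\gamma$, for a constituent $\gamma$ of $\bigwedge^q\mathfrak p^+$. The infinitesimal character of $\Pi_\infty$ is $(\lambda_1+1,\lambda_2,r-2,\dots,1)$, so $N$ gives equality in Parthasarathy's Dirac inequality. It must therefore be the smallest constituent of $\tau_{\mu\nu}\otimes\gamma$, which has multiplicity one. Explicitly,
$$(\gamma_1-\nu_1,\ \gamma_2-\nu_2,\ \gamma_3,\dots,\gamma_{r-2},\ \gamma_{r-1}+\mu_2,\ \gamma_r+\mu_1)=(2+n_1,\dots,2+n_r),$$
where $(n_i)$ is a permutation of $(\lambda_1,\lambda_2,0,\dots,0)$.

In particular $\gamma_{r-2}\ge2$. So the strict partition of $2r-3$ indexing $\gamma$ has second part at least $r-3$. The possibilities are as follows.

| Strict partition | $(\gamma_1-\gamma_2,\ \gamma_{r-1}-\gamma_r)$ | $\gamma_3$ |
|---|---|---|
| $(r,r-3)$ | $(2,0)$ | $2$ |
| $(r-1,r-2)$ | $(0,2)$ | $2$ |
| $(r-1,r-3,1)$ | $(1,1)$ | $4$ |
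| $(r-2,r-3,2)$ | $(0,0)$ | $5$ |

Any contributing type satisfies
$$m_-\le\nu_1-\nu_2=\gamma_1-\gamma_2+n_2-n_1,\qquad m_+\le\mu_1-\mu_2=\gamma_{r-1}-\gamma_r+n_r-n_{r-1}.$$
The first inequality in (8.1) forces equality in both bounds, and $\{n_2,n_r\}=\{\lambda_1,\lambda_2\}$. Then $n_3=0$, which leaves only the first two rows of the table.

The second inequality in (8.1) now gives $(m_-,m_+)=(\lambda_1+2,\lambda_2)$ in the first row, and $(\lambda_2,\lambda_1+2)$ in the second. In each case $\mu$ and $\nu$ are determined, and every multiplicity involved is at most one. The total dimension is at most two. ∎

*Proof of Theorem 1.2.* By Proposition 8.1, the values of the rational linear forms on $[x]$ span an $E$-subspace of $M_{\mathbb C}$ of dimension at most two. Since $\varphi^\delta=\varphi$, this subspace contains all the $\rho(\xi_a)$ and all the $\rho(\xi_a')$.

By (1.1), one of the determinants $\det(\operatorname{reg}\xi_a,\operatorname{reg}\xi_a')$ is non-zero. Every other term of (1.1) is then an $E$-multiple of it. Rescaling that $\xi_a$ gives the theorem. ∎
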